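\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb{N}}

\begin{document}
\title[The weak fixed point property]{Scattered $C^{\ast}$-algebras and the
weak fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^{\ast}$-algebra has the weak fixed point property for
nonexpansive mappings if and only if it is scattered, and that the property
then holds for every equivalent norm. In particular, $C(L)$ has the weak fixed
point property exactly when the compact space $L$ is scattered. This settles
the case of $C[0,\omega^{\omega}]$, left open by Elton, Lin, Odell and Szarek
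in 1983. We also obtain the property for all spaces that embed isomorphically
into $C(L,Y)$, where $L$ is scattered and $Y$ has Szlenk index at most
$\omega$. The proofs rest on a version of Mazur's lemma for Lipschitz maps.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space has the weak fixed point property if every nonexpansive
self-mapping of a nonempty weakly compact convex subset has a fixed point.
Alspach \cite{Al} showed that $L^{1}[0,1]$ fails this property, and Maurey
\cite{Ma} showed that $c_{0}$ has it. If a compact space $L$ is not scattered,
then $C(L)$ contains $L^{1}[0,1]$ isometrically and so fails it too. In 1983,
Elton, Lin, Odell and Szarek \cite{ELOS} proved the weak fixed point property
of $C(L)$ for metrizable $L$ of finite Cantor--Bendixson height. Whether it
holds for all scattered $L$ has, to our knowledge, remained open, already for
the ordinal interval $L=[0,\omega^{\omega}]$.

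The subject has advanced quickly this year. The preprint \cite{OA} establishes
the fixed point property of reflexive spaces, and an extension to spaces with
the Radon--Nikod\'{y}m property is presented in a note of Tanaka (see
\cite[Section 6]{Bar}). Barroso \cite{Bar} proved the weak fixed point property
for all spaces isomorphic to a subspace of $c_{0}$, of a $c_{0}$-sum of Schur
spaces, or of $c_{0}(\ell_{p})$ with $p>(3+\sqrt{5})/2$. These results do not
reach $C[0,\omega^{\omega}]$. That space fails the Radon--Nikod\'{y}m property,
and it contains Schreier's weakly null sequence with an $\ell_{1}$ spreading
model, whereas Barroso's proofs for the spaces just listed need sums of weakly
null vectors to grow slowly.

Our use of fragmentability is suggested by Wi\'{s}nicki's work on amenable semigroups
\cite[Lemmas 3.2 and 4.1]{Wi}, which builds on Bartoszek \cite{Ba}. There,
fragmentability supplies one small piece of a compact set, a count of small
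balls turns weak compactness into norm compactness, and norm compactness forces
a minimal convex set to be a point. The count is made with an invariant
measure, whose existence depends on weak continuity of the mappings. We have no
weak continuity. We work instead with finitely supported probability measures
on a sequence of resolvents, and we count balls against an uncountable chain of
weak limits. Fragmentability is used on the dual side, where it supplies an
isolated point or a minimal projection at each step of an exhaustion argument.

In Section 3 we introduce a nonlinear form $(NM)$ of Mazur's lemma and show
that it implies the weak fixed point property under every renorming (Theorem
\ref{Main}). We then prove $(NM)$ for $C(L,Y)$, where $L$ is scattered and $Y$
has Szlenk index at most $\omega$ or the Schur property (Theorem \ref{CLY}).
This solves the problem for $C(L)$ (Theorem \ref{CL}). It also contains the
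results of \cite{Bar} quoted above, with $c_{0}(\ell_{p})$ now covered for all
$1\leq p<\infty$.

The implications are collected below. The arrow $\hookrightarrow$ denotes an
isomorphic embedding, and the properties are defined in Section 2.
\begin{equation*}
\begin{array}{ccccc}
X\hookrightarrow C(L,Y),\ L\text{ and }Y\text{ as above} & & & & \\
\Downarrow & & & & \\
(NM) & \Rightarrow & (W^{\prime}) & \Rightarrow & (W)\\
\Uparrow & & & & \\
X\hookrightarrow \text{a scattered }C^{\ast}\text{-algebra} & & & &
\end{array}
\end{equation*}

Section 4 treats the noncommutative problem. We show that a $C^{\ast}$-algebra
has the weak fixed point property if and only if it is an Asplund space
(Theorem \ref{Cstar}). We do not settle the case of general Asplund spaces, and
our results do not contain the theorem of \cite{OA}.

Three further ideas are borrowed. Compositions of resolvents and convex
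combinations are used in \cite{OA} and \cite{Bar}. Lemma \ref{average} adapts
the concentration argument of Kalton and Randrianarivony \cite{KR}. Playing
$\omega_{1}$ against separability is familiar from the theory of ordinal
indices, beginning with Szlenk \cite{Sz}.

\section{Preliminaries}

Complex Banach spaces are regarded as real ones, compact spaces are Hausdorff,
and $\N=\{1,2,\dots\}$. Two facts will be used without comment. Continuous
seminorms are weakly lower semicontinuous. Countably many relatively weakly
compact sequences converge weakly along a common subsequence, by the
Eberlein--\v{S}mulian theorem and a diagonal argument.

A mapping is nonexpansive if it is $1$-Lipschitz. We need the Goebel--Karlovitz
lemma.

\begin{lemma}[\cite{Go, Ka}]\label{GK}
Let $K$ be minimal among the nonempty weakly compact convex sets invariant
under a nonexpansive mapping $T$. If $z_{m}\in K$ and
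$\Vert Tz_{m}-z_{m}\Vert\to0$, then $\Vert z_{m}-b\Vert\to\diam K$ for every
$b\in K$.
\end{lemma}

A subset of a dual Banach space is fragmented if each of its nonempty subsets
has nonempty relatively weak$^{\ast}$ open subsets of arbitrarily small norm
diameter. A Banach space is Asplund if and only if its dual ball is fragmented,
or equivalently its dual has the Radon--Nikod\'{y}m property. A compact space
$L$ is scattered if each of its nonempty subsets has a relatively isolated
point. This says that the set of point evaluations in $C(L)^{\ast}$ is
fragmented, and it holds if and only if $C(L)$ is Asplund \cite{NP}. Continuous
Hausdorff images of scattered compact spaces are scattered, and a compact space
that is not scattered maps continuously onto $[0,1]$ (see \cite{PS}).

For a set $I$, let $P(I)$ be the set of finitely supported probability measures
on $I$ with rational values, with the metric
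\begin{equation*}
d(\mu,\nu)=\frac12\sum_{i\in I}|\mu(i)-\nu(i)|.
\end{equation*}
It has diameter at most $1$ and is countable when $I$ is. The Dirac measure at
$i$ is denoted by $\delta_{i}$. A sequence $(\mu_{m})$ in $P(\N)$ is called
\emph{escaping} if $\mu_{m}$ is supported in $[m,\infty)$ for every $m$.

We shall deal with the following properties of a Banach space $X$.

\begin{enumerate}
\item[$(W)$:] \textit{$X$ has the weak fixed point property.}

\item[$(W^{\prime})$:] \textit{Every Banach space isomorphic to a subspace of
$X$ has the weak fixed point property.}

\item[$(NM)$:] \textit{For every Lipschitz map $\Phi:P(\N)\to X$ with
relatively weakly compact range there is an escaping sequence $(\mu_{m})$ such
that $(\Phi(\mu_{m}))$ converges in norm.}

\item[$(A)$:] \textit{For every $\varepsilon>0$ there is $M>0$ such that
$\limsup_{m}\Vert x+x_{m}\Vert\leq\Vert x\Vert+\varepsilon$ whenever
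$\Vert x\Vert\geq M$ and $(x_{m})$ is a weakly null sequence in the unit ball.}
\end{enumerate}

For affine $\Phi$, the conclusion of $(NM)$ is Mazur's lemma and holds in every
space. Property $(NM)$ is invariant under isomorphisms and passes to closed
subspaces. As $P(\N)$ is countable, it is enough to verify it for separable
subspaces.

Schur spaces clearly have $(A)$. So do asymptotically uniformly smooth spaces,
that is, those for which
\begin{equation*}
\bar\rho(t)=\sup_{\Vert x\Vert=1}\ \inf_{Z}\ \sup_{z\in Z,\,\Vert z\Vert\leq1}
\Vert x+tz\Vert-1
\end{equation*}
is $o(t)$ as $t\to0$, where $Z$ runs over the closed subspaces of finite
codimension. Indeed, the distance from a weakly null sequence to such a $Z$
tends to $0$, so the upper limit in $(A)$ is at most
$\Vert x\Vert+\Vert x\Vert\bar\rho(1/\Vert x\Vert)$. The condition that the
Szlenk index is at most $\omega$ passes to subspaces, and a separable space
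satisfying it has an equivalent asymptotically uniformly smooth norm
\cite{KOS}. Nothing else about this index will be needed.

\section{Nonexpansive mappings in spaces of continuous functions}

We shall reach norm convergence through larger and larger seminorms. Up to and
including Lemma \ref{average}, $X$ is a separable Banach space and $p,q$ are
continuous seminorms on $X$. A map $\Phi:P(I)\to X$ is called \emph{admissible}
if it is nonexpansive and its range is relatively weakly compact.

\begin{definition}
Let $\varepsilon\geq0$. We say that $p$ satisfies $M(\varepsilon)$ if for every
countable family $\mathcal{F}$ of admissible maps on $P(\N)$ there is an
escaping sequence $(\mu_{m})$ such that, for each $\Phi\in\mathcal{F}$, the
sequence $(\Phi(\mu_{m}))$ has a weak limit $b_{\Phi}$ and
\begin{equation*}
\limsup_{m}p(\Phi(\mu_{m})-b_{\Phi})\leq\varepsilon.
\end{equation*}
We call $p$ a \emph{Mazur seminorm} if it satisfies $M(\varepsilon)$ for every
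$\varepsilon>0$.
\end{definition}

The zero seminorm is Mazur, and so are positive multiples of Mazur seminorms.
Since $\Vert\Phi(\mu_{m})-b_{\Phi}\Vert\leq1$, we also have an approximation
principle:
\begin{equation}\label{approx}
\begin{array}{l}
\text{if for each }\eta>0\text{ there is a Mazur seminorm }p\\
\text{with }q\leq p+\eta\Vert\cdot\Vert,\text{ then }q\text{ is Mazur.}
\end{array}
\end{equation}

The first lemma records a weak limit as a new point of the index set.

\begin{lemma}\label{extend}
Suppose that $p$ satisfies $M(\varepsilon)$. Let $I$ be a countable set,
$i_{1},i_{2},\dots$ distinct points of $I$, $w\notin I$, and let $\mathcal{F}$
be a countable family of admissible maps on $P(I)$. Then there are
$\nu_{m}\in P(\{i_{k}:k\geq m\})$ such that, for every $\Phi\in\mathcal{F}$,
the formula
\begin{equation*}
\Phi(\lambda+t\delta_{w})=\text{\rm weak-}\lim_{m}\Phi(\lambda+t\nu_{m}),
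\quad t\in[0,1]\cap\mathbb{Q},\ \lambda\in(1-t)P(I),
\end{equation*}
defines an admissible extension of $\Phi$ to $P(I\cup\{w\})$, and
\begin{equation*}
\limsup_{m}p\big(\Phi(\lambda+t\nu_{m})-\Phi(\lambda+t\delta_{w})\big)
\leq t\varepsilon.
\end{equation*}
The range of the extension lies in the weak closure of the original range.
\end{lemma}

\begin{proof}
For $t>0$, the maps
\begin{equation*}
P(\N)\ni\mu\mapsto t^{-1}\Phi\Big(\lambda+t\sum_{k}\mu(k)\delta_{i_{k}}\Big)
\end{equation*}
are admissible, and there are countably many of them. Let $(\mu_{m})$ be given
by $M(\varepsilon)$ for this family and put
$\nu_{m}=\sum_{k}\mu_{m}(k)\delta_{i_{k}}$. The weak limits then exist and
satisfy the stated estimate. The extension is nonexpansive because
\begin{equation*}
d(\lambda+t\nu_{m},\lambda'+t'\nu_{m})\leq
d(\lambda+t\delta_{w},\lambda'+t'\delta_{w}). \qedhere
\end{equation*}
\end{proof}

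The next lemma is the main step of the paper. A diagonal argument does not
prove it, because the limits $b_{\Phi}$ depend on $\varepsilon$ and may stay far
apart as $\varepsilon\to0$. This is where we count small balls.

\begin{lemma}\label{count}
Every Mazur seminorm satisfies $M(0)$.
\end{lemma}

\begin{proof}
Let $p$ be Mazur and let $\Phi_{1},\Phi_{2},\dots$ be admissible maps on
$P(\N)$. Order $\Omega=\omega_{1}\times\N$ lexicographically and identify $\N$
with $\{0\}\times\N$. For each ordinal $0<\alpha<\omega_{1}$ choose ordinals
$\alpha_{k}<\alpha$, $k\in\N$, such that every $\beta<\alpha$ satisfies
$\beta\leq\alpha_{k}$ for all large $k$.

We extend all the maps $\Phi_{i}$ to $P(\Omega)$ by transfinite recursion. Let
$w=(\alpha,n)$ with $\alpha>0$, and let $I_{w}$ be the countable set of
predecessors of $w$. Since supports are finite, the earlier steps define each
$\Phi_{i}$ on $P(I_{w})$ as a nonexpansive map into the weak closure of its
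original range. We adjoin $w$ by Lemma \ref{extend}, with
$i_{k}=(\alpha_{k},k)$ and $\varepsilon=2^{-n-1}$.

Define pseudometrics $\rho_{1}\leq\rho_{2}\leq\dots$ on $P(\Omega)$ by
\begin{equation*}
\rho_{r}(\kappa,\mu)=\max_{i\leq r}p(\Phi_{i}(\kappa)-\Phi_{i}(\mu)).
\end{equation*}
The construction has the following consequence. If $w=(\alpha,n)$,
$\beta<\alpha$, $t\in(0,1]$ is rational, $\lambda\in(1-t)P(I_{w})$ and
$m,r\in\N$, then
\begin{equation}\label{replace}
\rho_{r}(\lambda+t\delta_{w},\lambda+t\nu)\leq t2^{-n}
\quad\text{for some }\nu\in P([\beta,\alpha)\times[m,\infty)).
\end{equation}

Write $P_{\alpha,n}=P(\{\alpha\}\times[n,\infty))$. We claim that for all
$\beta<\alpha<\omega_{1}$, $n,m,r\in\N$ and $\kappa\in P_{\alpha,n}$,
\begin{equation}\label{descend}
\rho_{r}(\kappa,\mu)\leq2^{1-n}\quad\text{for some }\mu\in P_{\beta,m}.
\end{equation}
To see this, put $c(\sigma)=\sum_{(\gamma,k)}\sigma(\gamma,k)2^{1-k}$ for
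$\sigma\in P(\Omega)$, so that $c(\kappa)\leq2^{1-n}$. Start from $\kappa$ and
repeat the following operation as long as the largest point $w=(\gamma,k)$ of
the current support has $\gamma>\beta$. If $t$ is the mass at $w$, replace
$t\delta_{w}$ by $t\nu$, where $\nu$ is given by \eqref{replace} and is
supported in $[\beta,\gamma)\times[\max\{m,k+1\},\infty)$. This moves the
measure by at most $t2^{-k}$ in $\rho_{r}$ and lowers $c$ by at least
$t2^{-k}$. The largest point of the support strictly decreases, so the process
stops after finitely many steps at a measure $\mu$ with
$\rho_{r}(\kappa,\mu)\leq c(\kappa)$. Every point of the support of $\mu$ has
first coordinate $\beta$. It was therefore introduced by a replacement, and its
second coordinate is at least $m$. This proves \eqref{descend}.

As $X$ is separable, $P(\Omega)$ is covered for each $n$ by countably many sets
of $\rho_{n}$-diameter at most $2^{-n}$. We construct sets
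$E_{n}\subset P(\Omega)$ such that
\begin{enumerate}
\item[(a)] $E_{n}$ has $\rho_{n}$-diameter at most $2^{-n}$,
\item[(b)] $E_{n}$ meets $P_{\alpha,n}$ for uncountably many $\alpha$,
\item[(c)] each point of $E_{n+1}$ is within $\rho_{n}$-distance $2^{1-n}$ of
a point of $E_{n}$.
\end{enumerate}
For $E_{1}$ take a member of the first cover that contains uncountably many of
the measures $\delta_{(\alpha,1)}$. Suppose that $E_{n}$ is given. For every
$\beta<\omega_{1}$, the set $E_{n}$ meets some $P_{\alpha,n}$ with
$\alpha>\beta$, so \eqref{descend} yields $\sigma_{\beta}\in P_{\beta,n+1}$
within $\rho_{n}$-distance $2^{1-n}$ of a point of $E_{n}$. Uncountably many of
the $\sigma_{\beta}$ lie in one member of the next cover. Let $E_{n+1}$ consist
of these.

Now choose $\kappa_{n}\in E_{n}\cap P_{\alpha,n}$ for some $\alpha>0$, and use
\eqref{descend} to find $\mu_{n}\in P_{0,n}$ with
$\rho_{n}(\kappa_{n},\mu_{n})\leq2^{1-n}$. Then $(\mu_{n})$ is an escaping
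sequence in $P(\N)$. By (a) and (c),
$\rho_{n}(\kappa_{n},\kappa_{n+1})\leq3\cdot2^{-n}$, whence
\begin{equation*}
\rho_{n}(\mu_{n},\mu_{n+1})\leq6\cdot2^{-n}.
\end{equation*}
Thus $(\Phi_{i}(\mu_{n}))_{n}$ is $p$-Cauchy for every $i$. Pass to a
subsequence along which each of these sequences has a weak limit $b_{i}$. Then
\begin{equation*}
p(\Phi_{i}(\mu_{n})-b_{i})\leq
\liminf_{m}p(\Phi_{i}(\mu_{n})-\Phi_{i}(\mu_{m}))\to0
\quad\text{as }n\to\infty. \qedhere
\end{equation*}
\end{proof}

Exact convergence in one seminorm gives approximate convergence in a larger
one, by averaging. Call a sequence $(x_{m})$ \emph{$p$-null} if it lies in the
unit ball, tends weakly to $0$, and $p(x_{m})\to0$. A \emph{$p$-null tree} of
height $j$ is a family $(x_{s})$, indexed by the nonempty sequences $s$ of
natural numbers of length at most $j$, such that $(x_{s,m})_{m}$ is $p$-null
for every $s$ of length less than $j$, including the empty one. We say that $q$
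is \emph{averageable over $p$} if there are constants $c_{j}=o(j)$ such that
\begin{equation*}
\limsup_{m_{1}}\cdots\limsup_{m_{j}}
q(x_{m_{1}}+x_{m_{1},m_{2}}+\dots+x_{m_{1},\dots,m_{j}})\leq c_{j}
\end{equation*}
for every $p$-null tree of height $j$. The seminorm $p$ is averageable over
itself, with $c_{j}=0$, and finite sums of seminorms averageable over $p$ are
averageable over $p$.

\begin{lemma}\label{average}
If $p$ is Mazur and $q$ is averageable over $p$, then $q$ is Mazur.
\end{lemma}

\begin{proof}
Let $\Phi_{1},\Phi_{2},\dots$ be admissible maps on $P(\N)$, let
$\varepsilon>0$, and fix $j$ with $c_{j}<j\varepsilon$. By Lemma \ref{count},
$p$ satisfies $M(0)$. Apply Lemma \ref{extend} with $M(0)$ and $i_{k}=k$ to
adjoin new points $w_{j},w_{j-1},\dots,w_{1}$ to $\N$, in this order. Let
$(\nu_{m}^{l})_{m}$ be the escaping sequence that defines the extension to
$w_{l}$. For $s=(m_{1},\dots,m_{l})$, $0\leq l\leq j$, set
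\begin{equation*}
\kappa_{s}=\frac1j\big(\nu_{m_{1}}^{1}+\dots+\nu_{m_{l}}^{l}
+\delta_{w_{l+1}}+\dots+\delta_{w_{j}}\big).
\end{equation*}
For $l<j$ we have $d(\kappa_{s,m},\kappa_{s})=1/j$, and all points of the
support of $\kappa_{s}$ other than $w_{l+1}$ were present when $w_{l+1}$ was
adjoined. Hence, for each $i$, the vectors
\begin{equation*}
x_{s,m}=j\big(\Phi_{i}(\kappa_{s,m})-\Phi_{i}(\kappa_{s})\big)
\end{equation*}
form a $p$-null tree. Its sum along a branch $s\in\N^{j}$ equals
$j(\Phi_{i}(\kappa_{s})-\Phi_{i}(\kappa_{\emptyset}))$.

Upper limits commute with finite maxima. So for each $r$ we can choose
$m_{1},\dots,m_{j}\geq r$ successively in such a way that
$\mu_{r}=\kappa_{m_{1},\dots,m_{j}}$ satisfies
\begin{equation*}
q(\Phi_{i}(\mu_{r})-\Phi_{i}(\kappa_{\emptyset}))<\varepsilon,
\quad i\leq r.
\end{equation*}
The sequence $(\mu_{r})$ is escaping. Along a subsequence, each
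$(\Phi_{i}(\mu_{r}))_{r}$ has a weak limit $b_{i}$, and
$q(b_{i}-\Phi_{i}(\kappa_{\emptyset}))\leq\varepsilon$. Therefore $q$ satisfies
$M(2\varepsilon)$.
\end{proof}

We turn to the link with fixed points. The resolvent estimates in the proof are
standard (compare \cite[Section 2]{Bar}). The new point is that the resolvents
can be assembled into one Lipschitz map on $P(\N)$.

\begin{theorem}\label{Main}
Every Banach space with property $(NM)$ has property $(W^{\prime})$.
\end{theorem}

\begin{proof}
Since $(NM)$ passes to isomorphic copies of subspaces, it suffices to prove
$(W)$. Suppose that it fails. By Zorn's lemma there is a fixed point free
nonexpansive mapping $T$ of a minimal weakly compact convex set $K$, and after
scaling, $\diam K=1$.

Put $k_{1}=2$ and $k_{n}=n(k_{1}+\dots+k_{n-1})$ for $n\geq2$. For $x\in K$,
the contraction principle gives a unique $R_{n}x\in K$ with
\begin{equation*}
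R_{n}x=\frac{1}{k_{n}}x+\Big(1-\frac{1}{k_{n}}\Big)TR_{n}x.
\end{equation*}
This equation shows that $R_{n}$ is nonexpansive and that
\begin{equation*}
\Vert TR_{n}x-R_{n}x\Vert\leq\frac1{k_{n}},\qquad
\Vert R_{n}x-x\Vert\leq k_{n}\Vert Tx-x\Vert.
\end{equation*}
Consequently, for $z\in R_{n}(K)$,
\begin{equation}\label{resolvent}
\Vert R_{1}\cdots R_{n-1}z-z\Vert\leq\sum_{i<n}\Vert R_{i}z-z\Vert\leq\frac1n.
\end{equation}

Fix $a\in K$. For $\mu\in P(\N)$ define
\begin{equation*}
G_{i}^{\mu}(x)=R_{i}\big((1-\mu(i))x+\mu(i)a\big),\qquad
\Phi_{N}(\mu)=G_{1}^{\mu}\cdots G_{N}^{\mu}(a).
\end{equation*}
Each $G_{i}^{\mu}:K\to K$ is $(1-\mu(i))$-Lipschitz, and
$\Vert G_{i}^{\mu}x-G_{i}^{\nu}x\Vert\leq|\mu(i)-\nu(i)|$. Changing one factor
at a time, we get $\Vert\Phi_{N}(\mu)-\Phi_{N}(\nu)\Vert\leq2d(\mu,\nu)$. As
$P(\N)$ is countable, a subsequence of $(\Phi_{N})$ converges pointwise weakly
to a $2$-Lipschitz map $\Phi:P(\N)\to K$.

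Let $\mu$ be supported in $[n,l]$. The mapping
$G_{1}^{\mu}\cdots G_{l}^{\mu}$ has Lipschitz constant at most
$\prod_{i}(1-\mu(i))\leq\exp(-1)<1/2$. Hence
$\Vert\Phi_{N}(\mu)-\Phi_{l}(\mu)\Vert\leq1/2$ for all $N\geq l$, and so
$\Vert\Phi(\mu)-\Phi_{l}(\mu)\Vert\leq1/2$. Moreover $G_{i}^{\mu}=R_{i}$ for
$i<n$, so that $\Phi_{l}(\mu)=R_{1}\cdots R_{n-1}z$ for some $z\in R_{n}(K)$.
By \eqref{resolvent},
\begin{equation}\label{near}
\Vert\Phi(\mu)-z\Vert\leq\frac12+\frac1n,\qquad
\Vert Tz-z\Vert\leq\frac1{k_{n}}.
\end{equation}

Property $(NM)$ gives an escaping sequence $(\mu_{m})$ such that
$\Phi(\mu_{m})$ converges in norm to some $b\in K$. The corresponding points
$z_{m}$ in \eqref{near} satisfy $\Vert Tz_{m}-z_{m}\Vert\to0$ and
$\limsup_{m}\Vert z_{m}-b\Vert\leq1/2$. This contradicts Lemma \ref{GK}.
\end{proof}

It remains to build up the norm from the zero seminorm. Fragmentability ensures
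that the process cannot stop early.

\begin{theorem}\label{CLY}
Let $L$ be a scattered compact space and let $Y$ be a Banach space that has
Szlenk index at most $\omega$ or has the Schur property. Then $C(L,Y)$ has
property $(NM)$, and hence property $(W^{\prime})$.
\end{theorem}

\begin{proof}
Countably many functions $x_{n}\in C(L,Y)$ take their values in a separable
closed subspace of $Y$, and they factor through the metrizable scattered image
of $L$ under $t\mapsto(x_{n}(t))_{n}$. We may therefore assume that $L$ is
metric and $Y$ is separable. After renorming $Y$, we may also assume that it
has $(A)$. By Lemma \ref{count}, it is enough to show that the norm of the
separable space $X=C(L,Y)$ is Mazur.

For real-valued $e\in C(L)$ put $p_{e}(x)=\Vert ex\Vert$. Call an open set
$U\subset L$ good if $p_{e}$ is Mazur for every $e$ that vanishes off $U$. The
empty set is good. If $e$ vanishes off the union of a chain of good sets, then
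by compactness $e$ is a uniform limit of functions that each vanish off some
member of the chain. So the union is good, by \eqref{approx}. Let $U$ be a
maximal good set and suppose that $U\neq L$. Choose an isolated point $t_{0}$
of $L\setminus U$. Then $U\cup\{t_{0}\}$ is open, and we shall show that it is
good.

Let $h=\dist(\cdot,L\setminus U)$, so that $p_{h}$ is Mazur, and let
$q(x)=\Vert x(t_{0})\Vert$. Given $\varepsilon>0$, take $M$ from $(A)$. For
every $x\in X$ and every weakly null sequence $(x_{m})$ in the unit ball,
\begin{equation*}
\limsup_{m}\max\{q(x+x_{m}),M+1\}\leq\max\{q(x),M+1\}+\varepsilon.
\end{equation*}
Iterating this from $x=0$ bounds the iterated upper limit of $q$ on a tree of
height $j$ by $M+1+j\varepsilon$. Since $\varepsilon$ is arbitrary, $q$ is
averageable over $p_{h}$. By Lemma \ref{average}, $p=p_{h}+q$ is Mazur.

Now let $e$ vanish off $U\cup\{t_{0}\}$, with $\Vert e\Vert\leq1$. Fix $x\in X$,
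$\eta>0$ and a $p$-null sequence $(x_{m})$. The set
\begin{equation*}
D=\{t\in L:\Vert e(t)x(t)\Vert\geq q(x)+\eta\}
\end{equation*}
is a compact subset of $U$. Thus $h$ is bounded away from $0$ on $D$, and
$x_{m}\to0$ uniformly there. Off $D$ we have
$\Vert e(t)(x+x_{m})(t)\Vert\leq q(x)+\eta+1$. As $\eta$ is arbitrary and
$q(x_{m})\to0$, the function $g=\max\{p_{e},q+1\}$ satisfies
\begin{equation*}
\limsup_{m}g(x+x_{m})\leq g(x).
\end{equation*}
Hence $p_{e}$ is averageable over $p$, with $c_{j}=g(0)=1$, and so it is Mazur.
This shows that $U\cup\{t_{0}\}$ is good, contrary to maximality. Therefore
$U=L$, and the choice $e=1$ finishes the proof.
\end{proof}

When $L$ is a point, we obtain the weak fixed point property for every space of
Szlenk index at most $\omega$. When $L$ is a convergent sequence, we obtain it
for every renorming of $c_{0}(\ell_{p})$, $1\leq p<\infty$. The scalar case
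removes the restriction on the height from the theorem of Elton, Lin, Odell and
Szarek.

\begin{theorem}\label{CL}
For a compact space $L$ the following are equivalent:
\begin{enumerate}
\item[(i)] $L$ is scattered,
\item[(ii)] every Banach space isomorphic to a subspace of $C(L)$ has the weak
fixed point property,
\item[(iii)] $C(L)$ has the weak fixed point property.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{CLY} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is
trivial. If $L$ is not scattered, then $C(L)$ contains $C[0,1]$ isometrically.
By the Banach--Mazur theorem it contains $L^{1}[0,1]$ isometrically, and (iii)
fails by \cite{Al}.
\end{proof}

Bruck's retraction method adds a description of the fixed point sets. It
applies to the spaces above and to those of the next section.

\begin{theorem}\label{retract}
Let $K$ be a nonempty weakly compact convex subset of a Banach space with
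property $(NM)$. Then the common fixed points of any commuting family of
nonexpansive self-mappings of $K$ form a nonempty nonexpansive retract of $K$.
\end{theorem}

\begin{proof}
Bruck \cite{Br} proved this conclusion for every weakly compact convex set $K$
such that each nonexpansive $T:K\to K$ has a fixed point in each nonempty
closed convex $T$-invariant subset. Theorem \ref{Main} verifies that
hypothesis.
\end{proof}

\section{Nonexpansive mappings in $C^{\ast}$-algebras}

Fixed point properties of $C^{\ast}$-algebras were studied by Dhompongsa,
Fupinwong and Lawton \cite{DFL}, who considered the weak fixed point property
for algebras generated by two projections. The lemmas of Section 3 lead to a
characterization valid for all $C^{\ast}$-algebras.

A nonzero projection $f$ in a $C^{\ast}$-algebra $B$ is minimal if
$fBf=\mathbb{C}f$. A $C^{\ast}$-algebra is called scattered if it satisfies the
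equivalent conditions of the next lemma. The notion goes back to Jensen
\cite{Je}. For the equivalences see \cite{GhKo} and, for the last condition,
\cite{Ch}.

\begin{lemma}\label{scattered}
For a $C^{\ast}$-algebra $A$ the following are equivalent:
\begin{enumerate}
\item[(i)] every nonzero quotient of $A$ contains a minimal projection,
\item[(ii)] every self-adjoint element of $A$ has countable spectrum,
\item[(iii)] $A^{\ast}$ has the Radon--Nikod\'{y}m property, that is, $A$ is an
Asplund space.
\end{enumerate}
\end{lemma}

By (ii), the class is closed under taking $C^{\ast}$-subalgebras and
unitizations. In the next proof, closed ideals take the place of open sets and
minimal projections take the place of isolated points.

\begin{theorem}\label{CstarNM}
Every scattered $C^{\ast}$-algebra has property $(NM)$.
\end{theorem}

\begin{proof}
We may assume that the algebra $A$ is separable and unital. By Lemma
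\ref{count}, it is enough to show that its norm is Mazur. For $e\in A$ put
\begin{equation*}
p_{e}(x)=\Vert xe\Vert+\Vert x^{\ast}e\Vert.
\end{equation*}
By \eqref{approx}, the set of all $e$ for which $p_{e}$ is Mazur is norm
closed. Call a closed two-sided ideal good if it is contained in this set. The
zero ideal is good, and so is the closure of the union of a chain of good
ideals. Let $I$ be a maximal good ideal and suppose that $I\neq A$.

Since $I$ is separable, there is a positive $h\in I$ such that $hI$ is dense in
$I$. The seminorm $p_{h}$ is Mazur, and for every bounded sequence $(x_{m})$,
\begin{equation}\label{strict}
p_{h}(x_{m})\to0\quad\text{implies}\quad
\Vert x_{m}^{\ast}u\Vert\to0\ \text{ for all }u\in I.
\end{equation}
Let $\pi:A\to B=A/I$ be the quotient map, let $f\in B$ be a minimal projection,
and let $F$ be the linear span of $BfB$. Then $\pi^{-1}(F)$ is a two-sided
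ideal that properly contains $I$. Fix $e\in\pi^{-1}(F)$ with
$\Vert e\Vert\leq1$. We shall prove that $p_{e}$ is Mazur by applying twice the
inequality
\begin{equation}\label{square}
\Vert y+z\Vert^{2}\leq\Vert y\Vert^{2}+\Vert z\Vert^{2}
+2\Vert z^{\ast}y\Vert,
\end{equation}
which follows from the $C^{\ast}$-identity.

Write $v=\pi(e)=\sum_{k=1}^{n}a_{k}fb_{k}$ and $q(x)=\Vert\pi(x)v\Vert$. The
space $v^{\ast}Bv$ lies in the span of the elements $b_{k}^{\ast}fb_{l}$, so it
is finite-dimensional. Hence, if $x\in A$ and $(x_{m})$ is a weakly null
sequence in the unit ball, then $v^{\ast}\pi(x_{m}^{\ast}x)v\to0$ in norm. By
\eqref{square},
\begin{equation*}
\limsup_{m}q(x+x_{m})^{2}\leq q(x)^{2}+1.
\end{equation*}
Thus $q$ is averageable over $p_{h}$, with $c_{j}=\sqrt{j}$. The involution
maps $p_{h}$-null trees to $p_{h}$-null trees, so the same holds for
$x\mapsto q(x^{\ast})$. By Lemma \ref{average}, the seminorm
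\begin{equation*}
p(x)=p_{h}(x)+q(x)+q(x^{\ast})
\end{equation*}
is Mazur.

Now let $x\in A$ and let $(x_{m})$ be $p$-null. For every $u\in I$,
\begin{equation*}
\Vert(x_{m}e)^{\ast}xe\Vert\leq\Vert x_{m}^{\ast}u\Vert+\Vert xe-u\Vert.
\end{equation*}
Since $\dist(xe,I)=q(x)$, it follows from \eqref{strict} and \eqref{square}
that
\begin{equation*}
\limsup_{m}\Vert(x+x_{m})e\Vert^{2}\leq\Vert xe\Vert^{2}+1+2q(x).
\end{equation*}
Also $q(x+x_{m})\to q(x)$. By induction on $j$, every $p$-null tree of height
$j$ therefore satisfies
\begin{multline*}
\limsup_{m_{1}}\cdots\limsup_{m_{j}}
\Vert(x+x_{m_{1}}+\dots+x_{m_{1},\dots,m_{j}})e\Vert^{2}\\
\leq\Vert xe\Vert^{2}+j(1+2q(x))
\end{multline*}
for all $x\in A$. Taking $x=0$, we see that $y\mapsto\Vert ye\Vert$ is
averageable over $p$. As $p$ is invariant under the involution, so is
$y\mapsto\Vert y^{\ast}e\Vert$. By Lemma \ref{average}, $p_{e}$ is Mazur.

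It follows that the closure of $\pi^{-1}(F)$ is good, contrary to the
maximality of $I$. Hence $I=A$, and $p_{1}=2\Vert\cdot\Vert$ is Mazur.
\end{proof}

We arrive at the characterization announced in the introduction.

\begin{theorem}\label{Cstar}
For a $C^{\ast}$-algebra $A$ the following are equivalent:
\begin{enumerate}
\item[(i)] $A$ is scattered,
\item[(ii)] $A$ has property $(NM)$,
\item[(iii)] every Banach space isomorphic to a subspace of $A$ has the weak
fixed point property,
\item[(iv)] $A$ has the weak fixed point property,
\item[(v)] $A$ contains no linearly isometric copy of the real space
$L^{1}[0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorems \ref{CstarNM} and \ref{Main} give
(i)$\Rightarrow$(ii)$\Rightarrow$(iii). The implication
(iii)$\Rightarrow$(iv) is trivial, and (iv)$\Rightarrow$(v) is Alspach's
theorem \cite{Al}.

Suppose that $A$ is not scattered. By Lemma \ref{scattered}, some self-adjoint
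$a\in A$ has uncountable spectrum, and this spectrum contains a Cantor set
$\Delta$ with $0\notin\Delta$. Extend each real function $g\in C(\Delta)$ to a
function $\tilde g$ on $\mathbb{R}$ by setting $\tilde g(0)=0$, interpolating
linearly on the bounded gaps of $\Delta\cup\{0\}$, and continuing by constants.
Then $g\mapsto\tilde g(a)$ is a linear isometry of $C(\Delta)$ into $A$. Since
$C(\Delta)$ contains every separable Banach space isometrically, (v) fails.
\end{proof}

For example, the algebra of compact operators on a Hilbert space has the weak
fixed point property under every equivalent norm. If $G$ is a locally compact
group, then $C^{\ast}(G)$ has the weak fixed point property if and only if its
dual, the Fourier--Stieltjes algebra $B(G)$, has the Radon--Nikod\'{y}m
property.

In Theorems \ref{CLY} and \ref{CstarNM}, each step of the exhaustion can be
made with an arbitrarily small error. This is what makes the errors in Lemma
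\ref{count} summable. In a general Asplund space, fragmentability only provides
open pieces of a prescribed positive diameter, and we have not been able to
control the resulting accumulation of errors.

\begin{quest}
Does every Banach space with separable dual have property $(NM)$?
\end{quest}

By Theorem \ref{Main}, a positive answer would give the weak fixed point
property for all Asplund spaces.

\end{document}
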